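\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\def\<{\langle}
\def\>{\rangle}
\def\ii{{\rm i}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cT{\mathcal T}
\def\fa{\mathfrak a}
\def\fc{\mathfrak c}
\def\sM{\mathsf M}
\def\sJ{\mathsf J}
\def\se{\mathsf e}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\bj{\mathbf j}
\def\step#1{\smallskip\noindent\textbf{#1}}
\title{Infinite growth of Sobolev norms near KAM tori\\ for nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract}: {\it For almost every Fourier multiplier, each KAM torus of the cubic Schr\"odinger equation on the circle, the origin included, is accumulated in $H^p$, $p>3$, by initial data whose solutions have $H^p$ norm tending to infinity.}

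\section{Introduction}

For the nonlinear Schr\"odinger equation (NLS) with a Fourier multiplier, KAM theory produces linearly stable invariant tori for most multipliers. See Kuksin \cite{K1} and P\"oschel \cite{P1} for space dimension $d=1$, and Eliasson--Kuksin \cite{EK} for any $d$. As reported in \cite{CLY}, Eliasson asked in 2007 about the nonlinear stability of these tori. Over infinite time, this is tied to Bourgain's question \cite{B00} whether a Sobolev norm of a solution can be unbounded.

{\it Case 1. $d=1$.} Cong--Liu--Yuan \cite{CLY} proved, under Dirichlet conditions, that a solution starting $\delta$-close to a KAM torus in $H^p$ stays $2\delta$-close for $|t|\le\delta^{-\mathcal M}$, provided $p\ge 8(\mathcal M+7)^4+1$. This extends the theorem of Bambusi--Gr\'ebert \cite{BG} for the origin. They expected stability to fail over infinite time, on the evidence of the two-dimensional case. The instability results in one dimension that are closest to ours concern systems designed for the purpose: a wave equation with a modified Laplacian \cite{B96}, resonant equations with tailored potentials \cite{Gi}, nonlocal equations \cite{YL}, and lattices of pendulums \cite{GG}.

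{\it Case 2. $d>1$.} Long time stability of the tori is due to He--Shi--Yuan \cite{HSY}. On $\T^2$, four-wave resonances are abundant. They yield arbitrarily large finite growth \cite{CKSTT}, also with a convolution potential \cite{Gu} and near finite gap tori \cite{GHHMP}. Very recently Chen \cite{Ch} used them to construct solutions of the cubic NLS on $\T^2$ whose norms tend to infinity.

On the circle there are no nontrivial four-wave resonances. The cubic equation without multiplier is integrable, and a typical multiplier removes the resonances of all orders. We show that stability nevertheless fails in a very strong sense. Consider
\begin{equation}\label{nls}
\ii u_t=u_{xx}-M_\xi u+\varepsilon|u|^2u,\qquad x\in\T=\R/2\pi\Z,\qquad M_\xi e^{\ii jx}=\xi_je^{\ii jx}.
\end{equation}
Here $\xi$ belongs to $\Pi=\prod_{j\in\Z}[1,2]/\<j\>$, with $\<j\>=\max(1,|j|)$, and $\Pi$ carries the product of the uniform probability measures.

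\begin{thm}\label{main}
Let $\varepsilon\ne0$ and $p>3$. For almost every $\xi\in\Pi$ the following holds. Let $\cT$ be the origin, or any KAM torus of (\ref{nls}) in the sense of Definition \ref{def}. For every $v\in\cT$ and $\delta>0$ there is a solution $u$ of (\ref{nls}) such that
\[
\|u(0)-v\|_{H^p}<\delta,\qquad \sup_{t\ge0}\ d_{H^1}(u(t),\cT)<\delta,\qquad \lim_{t\to+\infty}\|u(t)\|_{H^p}=+\infty .
\]
\end{thm}

Thus, for the typical equation (\ref{nls}), none of these tori is Lyapunov stable in $H^p$, and Bourgain's question has a positive answer. The multipliers have the same decay as in \cite{CLY}. We use conservation of momentum, so the Dirichlet problem is not covered. We obtain no rate of growth, and we do not treat $1<p\le3$.

The paper is arranged as follows.\\
In \S 2, we define KAM tori and state two abstract theorems on connecting orbits.\\
In \S 3, we explain the mechanism and the origin of the ideas.\\
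In \S 4, we construct a partial normal form with three resonances.\\
In \S 5, we show that suitable resonances exist with positive probability.\\
In \S 6, we construct a new torus and a diffusing orbit (Theorem \ref{A}).\\
In \S 7, we prove Theorems \ref{B} and \ref{main}.\\
In \S 8, we prove an arithmetic lemma and give the KAM theorem that we use.

\section{Some notations and the abstract results}
\subsection{Some notations}
Write $u=\sum u_je^{\ii jx}$ and $\|u\|_p^2=\sum\<j\>^{2p}|u_j|^2$, and let $d_p$ be the distance in $H^p$. Multiplying a solution by $e^{2\ii\varepsilon\|u\|_0^2t}$ does not affect Theorem \ref{main}. So we study instead the flow $\dot u_j=\ii\,\partial H_\xi/\partial\bar u_j$ of
\begin{equation}\label{H}
H_\xi=\sum_j(j^2+\xi_j)|u_j|^2-\frac\varepsilon2\int_\T|u|^4\frac{dx}{2\pi}+\varepsilon\|u\|_0^4 .
\end{equation}
It is global in $H^p$ and conserves the mass $\sum|u_j|^2$ and the momentum $\sum j|u_j|^2$. We denote by $\{F,G\}$ the derivative of $F$ along the flow of $G$, and by $\sigma$ the symplectic form.

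\begin{defn}\label{def}
Let $n,\mathfrak h\ge0$, and let $\mathcal J\subset\Z$ have $n+\mathfrak h$ elements. Let $U(\theta,y,q,a,b)$ be a real analytic symplectic diffeomorphism from a neighborhood of $\T^n\times\{0\}$ in $\T^n\times\R^n\times\ell^2_p(\Z\setminus\mathcal J)\times\R^{\mathfrak h}\times\R^{\mathfrak h}$ onto an open subset of $H^p$. We call $\cT=U(\T^n\times\{0\})$ a KAM torus if the following hold.

(K1) Up to constants, the mass is $\mathbf e\cdot y+\sum|q_j|^2$ and the momentum is $\bj\cdot y+\sum j|q_j|^2$, with $\mathbf e,\bj\in\Z^n$.

(K2) Up to a constant and to terms vanishing to third order on $\cT$,
\[
H_\xi\circ U=\omega\cdot y+\tfrac12\mathsf Ay\cdot y+\sum\Omega_j|q_j|^2+\sum\Lambda_ia_ib_i .
\]
The matrix $\mathsf A$ is invertible, the $\Lambda_i$ are positive and distinct, and $\varpi_j=\Omega_j-j^2$ is bounded. On $\cT$ one has $\|\partial_{q_j}U-e^{\ii jx}\|_0\le1/2$ for large $|j|$.

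(K3) There are $\gamma,\tau>0$ such that $|k\cdot\omega+e+l\cdot\varpi|\ge\gamma(\<k\>+[l])^{-\tau}$ for all $(k,e)\in\Z^{n+1}\setminus\{0\}$ and all integer vectors $l$ with $|l|\le2$. Here $[l]$ is the largest $\<j\>$ with $l_j\ne0$, and $[0]=0$.
\end{defn}

We say that $\cT$ has {\it class} $\mathsf C\in\mathbb N$ if $\mathsf C$ bounds all the constants in this definition. This includes $1/\gamma$, $\|\mathsf A^{-1}\|$, the inverses of the $\Lambda_i$ and of their gaps, the inverse radius of analyticity of $U$, and the size of $U$ and $U^{-1}$. We write $u\in W^u(\cT)$ if $u$ is a solution that converges in $H^p$, at some exponential rate as $t\to-\infty$, to a solution lying on $\cT$.

\begin{rem}
The definition describes a Diophantine, reducible torus with nondegenerate twist, which is the usual output of KAM theory. Linearly stable tori have $\mathfrak h=0$. For the classical tori with small $\varepsilon$, the twist is $\mathsf A=\varepsilon({\rm Id}+o(1))$. The origin is the case $n=\mathfrak h=0$, $U={\rm id}$; it satisfies (K3) for almost every $\xi$ by the Borel--Cantelli lemma. Hyperbolic directions are allowed because our induction creates them.
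\end{rem}

\subsection{The abstract results}
Fix $\varepsilon\ne0$ and $p>3$. The next two theorems hold for almost every $\xi$, simultaneously for all KAM tori $\cT$ of $H_\xi$, all $K>1$ and all $0<\delta<1$.

\begin{thm}\label{A}(A connecting orbit)
There are a KAM torus $\cT'$, on which $\|\cdot\|_p\ge K$, and $u\in W^u(\cT')$ such that
\[
d_p(u(0),\cT)<\delta,\qquad\mbox{and}\qquad d_1(u(t),\cT)<\delta,\quad d_p(u(t),\cT)\le4K\quad\mbox{for all }t\le0 .
\]
\end{thm}

\begin{thm}\label{B}(Approximation of unstable manifolds)
Let $u\in W^u(\cT)$. There are a KAM torus $\cT'$, on which $\|\cdot\|_p\ge K$, a solution $\tilde u\in W^u(\cT')$ and a time $t^*\le0$ such that
\[
\|\tilde u(t)-u(t)\|_p<\delta\quad(t^*\le t\le0),\qquad d_1(\tilde u(t),\cT)<\delta\quad(t\le t^*).
\]
\end{thm}

\section{Some discussions and ideas of the proof}
We add to $\cT$ three blocks of $2r$ modes, at frequencies $N_1\ll N_2\ll N_3$. Each block carries one near resonance of order $2r$. A partial normal form, in the spirit of \cite{BG,CLY}, reduces the motion to a system modelled on
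\[
\tfrac12J_1^2+\lambda^2\cos\phi_1+\sum_{i=2,3}\left(f_iJ_i+\kappa_iJ_1J_i+\epsilon_i\cos\phi_i\right).
\]
The first block is a pendulum. The second splits its separatrices. The third contains one mode much higher than those which feed it, so a change of $J_3$ changes the $H^p$ norm by a large factor. Each turn of the pendulum kicks $J_3$, and we make the kicks add up. This is Arnold's mechanism \cite{Ar}, with nested arcs as in \cite{Mo}.

There are three difficulties. First, the coefficients above must be bounded from below, although the resonant ones cancel in the integrable case. We differentiate them in a single $\xi_j$ and compare the result with an upper bound obtained by counting the edges of trees. Secondly, the detunings must be exceptionally small. Among many integer resonances, a second moment argument finds some for which they are. Thirdly, the process must be repeated forever, while a normal form controls only a finite time. We therefore start the diffusing orbit exactly on the unstable manifold of a new KAM torus, placed at the saddle of the pendulum, and we run the induction backward in time.

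Adding modes to a KAM torus step by step is an idea of P\"oschel \cite{P2}, developed in \cite{BGR,BP}. Choosing modes in general position to remove unwanted resonances follows \cite{PP}. The final limit, in which each stage keeps the gain of the previous ones, is of the same kind as in \cite{Ch}.

\section{Partial normal form near a KAM torus}
\subsection{A chart with few nonlinear terms}
\begin{lem}\label{chart}
The chart of a KAM torus can be chosen of the form
\begin{equation}\label{U}
U=v(\theta)+w,\qquad w=\mathcal N(\theta)\hat y+\Psi(\theta)(q,a,b),\qquad y_i=\hat y_i+\tfrac12\sigma(w,\partial_{\theta_i}w),
\end{equation}
where the last equation defines $\hat y$. The functions $v$, $\mathcal N$ and $\Psi(0,a,b)$ are analytic in $(\theta,x)$, and
\[
\Psi(q,0,0)=\sum_j\Big(q_je^{\ii jx}\psi_j^+(\theta+\bj x)+\overline{q_je^{\ii jx}\psi_j^-(\theta+\bj x)}\Big).
\]
On a fixed complex strip, with constants depending only on the class,
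\begin{equation}\label{asy}
\psi_j^+-1,\ \psi_j^-=O(\<j\>^{-1}),\qquad \Omega_j=j^2+\xi_j+O(\<j\>^{-2}).
\end{equation}
Moreover, for $(k,e)\ne0$ and $|l|\le2$,
\begin{equation}\label{dio}
|k\cdot\omega+e+l\cdot\varpi|\ge\gamma'\<k\>^{-\tau'}.
\end{equation}
\end{lem}
\begin{proof}
Let $v+w$ be the 1-jet of the given chart along $\cT$. Its frame is symplectic. Hence it pulls $\frac12\sigma(u,du)$ back to $y\cdot d\theta$, plus the standard form in $(q,a,b)$, plus a closed form, with $y$ as in (\ref{U}). The new chart is therefore symplectic. It has the same symmetries and the same linearized flow, so (K1) and (K2) persist.

By (K1), translation by $x$ acts as $\theta\mapsto\theta+\bj x$, $q_j\mapsto e^{\ii jx}q_j$. This gives the analyticity in $x$ and the form of $\Psi$, with the $\psi_j^\pm$ uniformly bounded on a strip. Regard $V=-2\varepsilon(|v|^2-\|v\|_0^2)$ and $W=-\varepsilon v^2$ as functions of $\theta+\bj x$. The linearized equation reads
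\begin{align*}
\big(\Omega_j+k\cdot\omega-(j+k\cdot\bj)^2-\xi_{j+k\cdot\bj}\big)\widehat{\psi^+_j}(k)&=(V\psi_j^++W\psi_j^-)^{\wedge}(k),\\
-\big(\Omega_j+k\cdot\omega+(j+k\cdot\bj)^2+\xi_{-j-k\cdot\bj}\big)\widehat{\psi^-_j}(k)&=(V\psi_j^-+\bar W\psi_j^+)^{\wedge}(k).
\end{align*}
Only $|k|\le|j|^c$, with $c$ small, matters. We get $\psi_j^-=O(j^{-2})$, and $\widehat{\psi_j^+}(k)=O(1/j)$ if $k\cdot\bj\ne0$.

Mass conservation gives $\widehat V(k)=0$ when $k\cdot\bj=0$. For such $k$ the first right side is thus $O(1/j)$. Since $|\widehat{\psi^+_j}(0)|\ge1/2$, we obtain $\varpi_j=O(1/j)$. Then (K3) gives $\widehat{\psi_j^+}(k)=O(1/j)$ for all $k\ne0$. Symplecticity gives $|\widehat{\psi^+_j}(0)|=1+O(j^{-2})$, and we rotate $q_j$ by a constant phase. For $k\cdot\bj\ne0$ it follows that
\[
\widehat{\psi_j^+}(k)=-\widehat V(k)/(2j\,k\cdot\bj)+O(j^{-2}).
\]
Insert this in the equation for $k=0$. The terms $\pm k$ cancel, and (\ref{asy}) follows.

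For (\ref{dio}), drop from $l$ both indices if both exceed $C\<k\>^{\tau}$. Otherwise drop the larger one if it exceeds $C'\<k\>^{\tau^2}$. Apply (K3) to what remains, and use $\varpi_j=O(1/j)$.
\end{proof}

\subsection{The excited modes}
Let $r$ be a large odd integer, depending on $p,K,\delta$. Let $S_1,S_2,S_3$ be disjoint sets of $2r$ labels, with union $S$. Let $\ell^i\in\Z^S$ be supported on $S_i$, with $r$ entries $1$ and $r$ entries $-1$. Put $\Gamma=\sum\Z\ell^i$ and
\[
P_\mu(m)=\sum\mu_sm_s,\qquad E_\mu(m)=\sum\mu_sm_s^2,\qquad \mathcal X=\{m:\ P_{\ell^i}(m)=E_{\ell^i}(m)=0,\ i=1,2,3\}.
\]
For nonzero $\mu\in\{0,\pm1\}^{S_i}$ with $|\mu|\le r$, define rational functions by $t_{e_s}=1$, $t_{-e_s}=0$ and
\[
t_\mu=(E_\mu-P_\mu^2)^{-1}\sum t_{\mu_1}t_{\mu_2}t_{\mu_3}\qquad(|\mu|\ge2).
\]
The sum is over $\mu=\mu_1-\mu_2+\mu_3$ with disjoint nonempty supports. Split $\ell^i=\mu^i_+-\mu^i_-$, where the $\mu_\pm^i$ have disjoint supports of size $r$ and entries summing to $1$. Put $\delta_1=(\delta/20K)^2$.

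\begin{lem}\label{arith}
For large $r$ and any $R\ge2r$, there are an integer point $\nu\in\mathcal X$ and a modulus $\mathfrak q$ with the following properties. Let $m\in\mathcal X$, $m\equiv\nu\pmod{\mathfrak q}$, and $|\mu|\le10R$.

(S1) $P_\mu(m)\ne0$ unless $\mu\in\Gamma$. Also $E_\mu(m)\ne P_\mu(m)^2$ unless $\mu\in\Gamma$ or $\mu\in e_s+\Gamma$ for some $s$.

(S2) Let $j,j'$ be integers different from all $m_s$. If $\sum\mu_s=2$, then $(j+j',j^2+j'^2)\ne(P_\mu(m),E_\mu(m))$. If $\sum\mu_s=0$ and $(j-j',j^2-j'^2)=(P_\mu(m),E_\mu(m))$, then either $j=j'$ and $\mu\in\Gamma$, or
\begin{equation}\label{pair}
\mu\in\fc(e_s-e_{s'})+\Gamma,\qquad \fc\ge2,\qquad j+j'=m_s+m_{s'},\qquad j-j'=\fc(m_s-m_{s'}).
\end{equation}

(S3) $t_{\mu^i_\pm}(\nu)\ne0$.

(S4) Let $\sum_\pm$ denote the sum over the labels with $\ell^i_s=\pm1$. For each $i$, the ratio $\sum_+|\nu_s|^{-1}/\sum_-|\nu_s|^{-1}$ lies in $(\frac12,2)$, and $\sum_-|\nu_s|^{2p}<\delta_1\sum_+|\nu_s|^{2p}$.
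\end{lem}
The proof is in \S 8. We call $\{j,j'\}$ in (\ref{pair}), with $\fc\le R$, a {\it pair}. By (S1), distinct pairs are disjoint.

Let $N\to\infty$ and set
\[
\beta=\tfrac1{10}\min(1,p-3),\qquad X^{6+3\beta}=N^{(p+2)r},\qquad N_1=N,\quad N_2\asymp X^{1/3},\quad N_3\asymp X,
\]
with all $N_i\equiv1\pmod{\mathfrak q}$. We take $r$ so large that $N^{10p}\le X^\beta$. Then we take $R$ so large that
\[
\varrho:=N^{-R/100}\le X^{-100pr}.
\]
Constants may depend on $p,K,\delta,r,R,\nu$ and the class. The one exception is the notation $X^{Cp}$, in which $C$ is absolute. We write $A\lesssim B$ for $|A|\le C(\log N)^CB$, and $L=\log^2N$.

Match the labels of $S_i$ into $r$ couples of opposite signs. A {\it candidate} for block $i$ is a vector $N_i\nu|_{S_i}+\mathfrak q\,\mathsf w$. Here $\mathsf w\in\Z^{S_i}$ is constant on couples, $\sum\ell^i_s\nu_s\mathsf w_s=0$, and $|\mathsf w|\le N_i^{1/2}$. There are at least $cN_i^{(r-1)/2}$ candidates. Three candidates form a point $m\in\mathcal X$ with $m\equiv\nu\pmod{\mathfrak q}$. The actions of the first block will have size $\alpha_1$, and those of the others size $\alpha$, where
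\begin{equation}\label{amp}
\alpha_1=N^{-2p-2},\qquad \alpha\sum_{s\in S_3}\<m_s\>^{2p}=4K^2 .
\end{equation}
Note that $\alpha\asymp X^{-2p}$ and $\alpha_1^r\le X^{-9}$.

\subsection{Construct a partial normal form}
Fix a reference multiplier $\xi^0$ and a KAM torus $\cT^0$ of $H_{\xi^0}$ of class $\mathsf C$, with chart (\ref{U}). Suppose $|\xi_j-\xi^0_j|\le e^{-N}$ for $|j|\le N/4$. Put $\eta_j=\xi_j-\xi_j^0$ for $|j|>N/4$, so that $|\eta_j|\le1/\<j\>$.

Write $z_s=q_{m_s}$, and let $\zeta$ denote the other $q_j$. We call $\zeta,a,b$ the {\it outside} variables. The {\it charge} $\mu$ of a monomial records the exponent of $z_s$ minus that of $\bar z_s$. We write $z^\mu$ for the monomial of least degree with charge $\mu$. We use the algebra norm $\|q\|_*=\|q\|_1+N^{-1}\|q\|_p$.

\begin{thm}\label{NF}
There is a symplectic map $\Phi$, preserving mass and momentum, such that up to a constant
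\begin{equation}\label{nf}
H_\xi\circ U\circ\Phi=Z(y,z)+\sum\Omega_j(y,z)|\zeta_j|^2+\sum\Lambda_i(y,z)a_ib_i+\sum_{\rm pairs}2\,{\rm Re}\big(g_{jj'}(y,z)\bar\zeta_j\zeta_{j'}\big)+\mathcal R_3+\mathcal R .
\end{equation}
This holds for $\theta$ in a fixed strip and $|y|^{1/2},\|q\|_*,|a|,|b|<N^{-9/10}$. The polynomials $Z,\Omega_j,\Lambda_i$ contain only charges in $\Gamma$, and $g_{jj'}$ only the charges in (\ref{pair}). The polynomial $\mathcal R_3$ is at least cubic in the outside variables. All coefficients, except those of the quadratic part in (K2), are $\lesssim1$. The vector field of $\mathcal R$ is $O(\varrho^{30})$. If $\|z\|_p\le C$, $|y|\le N^{-2}$ and the outside variables are $O(\varrho)$, then
\begin{equation}\label{phys}
\Big\|U\circ\Phi-v(\theta)-\sum z_se^{\ii m_sx}\Big\|_p\lesssim N^{-1}.
\end{equation}
\end{thm}
\begin{proof}
\step{Step 1. Truncation.} Give weight $1$ to $q,a,b,\eta$ and weight $2$ to $y$. In (\ref{U}), cut the Fourier series of $v,\mathcal N,\Psi$ at $|k|\le L$ and expand $\hat y$ to weight $R$. Call the result $U^\sharp$. Let $H_0$ be the part of weight $2$ in (K2). Let $\mathcal P$ be the part of weights $3,\dots,R$ of $H_{\xi^0}(U^\sharp)$, and let $\mathcal Q=\sum\eta_j|U_j^\sharp|^2$. By analyticity, $H_\xi\circ U-H_0-\mathcal P-\mathcal Q$ can be put in $\mathcal R$.

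The polynomials $\mathcal P,\mathcal Q$ conserve mass and momentum and have Fourier indices $|k|\le CL$. Their coefficients are $\lesssim e^{-c|k|}$. These properties survive Poisson brackets, since a contracted index takes $O(L)$ values. By Young's inequality, the vector field of such a polynomial is bounded in $\|\cdot\|_*$, with constant $\lesssim1$.

\step{Step 2. Small divisors.} Take a monomial with at most two outside factors. If its hyperbolic part is neither $1$ nor some $a_ib_i$, its divisor is at least $1/\mathsf C$. Otherwise the divisor is $k\cdot\omega+e+l\cdot\varpi+O(1/N)$, where $e=E_\mu(m)+\sum l_jj^2$. By (\ref{dio}) it is at least $(\log N)^{-C}$, unless $k=e=0$. In that case conservation of mass and momentum, with (S1) and (S2), leaves exactly the monomials displayed in (\ref{nf}).

\step{Step 3. Lie transforms.} In a {\it first pass}, remove weight by weight the nonresonant monomials with at most one outside factor. In a {\it second pass}, remove those with two. The second pass changes neither $Z$ nor the restriction of $\Phi$ to $\zeta=a=b=0$. The transforms are analytic when the variables of weight $1$ are smaller than $N^{-1/2}$. On the stated domain the terms of weight above $R$ therefore contribute $O(N^{-R/3})$. At the points considered in (\ref{phys}), $\|q\|_*\le C/N$. So $\Phi$ moves $q,a,b,y$ by $\lesssim N^{-2}$ and $\theta$ by $\lesssim N^{-1}$. Together with (\ref{asy}), this gives (\ref{phys}).
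\end{proof}

\subsection{Estimates of the coefficients}
Put $I_s=|z_s|^2$, and let $Z_0(I)$ be the part of $Z(0,z)$ of charge zero. Let $w$ now denote $U^\sharp\circ\Phi$ restricted to $y=\zeta=a=b=0$, and $w_j$ its $j$-th Fourier coefficient in $x$.

Each coefficient produced by the Lie series is a sum of $\lesssim1$ terms indexed by trees. The vertices are monomials of $\mathcal P$ or $\mathcal Q$, with a root from $U^\sharp$ in the case of $w$. A factor $q_j$ or $\bar q_j$ is a leg of index $j$, and hyperbolic legs have index $0$. Each bracket with a generating function creates one edge. It either contracts two legs, or contracts $\theta$ with $y$, and then we give it index $0$. The uncontracted legs are the leaves.

By (\ref{U}), a vertex has at most four legs that do not come from $\hat y$. The legs from $\hat y$ have index $O(L)$, or come in twos with total momentum $O(L)$. Hang each such two on an auxiliary edge of index $0$. Then {\it at each vertex, all but four edges have index $O(L)$}. If the leaves below an edge are $z$ variables of total charge $\mu$, its index is $\pm P_\mu(m)+O(L)$.

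\begin{lem}\label{count}
(a) Consider a monomial in which exactly $\mathsf k$ labels of $S_i$ occur an odd number of times. If $\mathsf k=2r$, its coefficient in $Z$ is $\lesssim N_i^{4-2r}$. If $\mathsf k\le r$, its coefficient in $w_j$ is $\lesssim N_i^{1-\mathsf k}$.

(b) Let $|j|\ge N^3$. The coefficient in (\ref{nf}) of $|q_j|^2$ times a nonconstant monomial in the first block is $\lesssim1/|j|$.

(c) Let $j=m_s$. The coefficient of $|q_j|^2|q_{j'}|^2$ is $\frac\varepsilon2\delta_{jj'}+O(N^{-1/4})$, and that of $y_i|q_j|^2$ is $O(N^{-1/4})$. The Hessian of $Z$ in $y$ at the origin is $\mathsf A+O(N^{-1/4})$.
\end{lem}
\begin{proof}
(a) Only the first pass matters. Consider a monomial $z^\mu\bar\zeta_j$, and let $i'$ be the highest block on which $\mu\notin\Z\ell^{i'}$. If $\mu|_{S_{i'}}$ is not congruent to any $e_s$ modulo $\ell^{i'}$, then by (S1) the divisor is at least $cN_{i'}^2$. If it is congruent to $e_s$, then, since $N_{i'}\gg N_{i'-1}^2$,
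\begin{equation}\label{div}
\mbox{the divisor is at least }\ cN_{i'}|j-m_s|\ge cN_{i'} .
\end{equation}

For an edge $e$, let $\mathbf p(e)\subset S_i$ be the set of labels occurring an odd number of times below $e$. Call $e$ {\it heavy} if $2\le|\mathbf p(e)|\le2r-2$. By (S1), a heavy edge is an outside edge. It is thus the only outside leg of the generating function that created it. By momentum conservation, that function has the same charge as the leaves below $e$, up to sign and modulo $\Gamma$. So its divisor is at least $cN_i^2$. Distinct edges give distinct divisors.

Let $h(e)$ count the heavy edges at or below $e$. We claim that
\[
2h(e)\ge\min(|\mathbf p(e)|-1,\ 2r-4).
\]
Arguing by induction, we may assume $|\mathbf p(e)|\ge2$ and $|\mathbf p|\le2r-4$ for every child of $e$. An edge of index $O(L)$ has $\mathbf p=\emptyset$ or $S_i$, so the children of index $O(L)$ have $\mathbf p=\emptyset$. Suppose at most three children have $\mathbf p\ne\emptyset$. They contribute at least $|\mathbf p(e)|-3$, and either $e$ is heavy and adds $2$, or $|\mathbf p(e)|\ge2r-1$. Suppose four children have $\mathbf p\ne\emptyset$. Then $e$ has index $O(L)$, so $\mathbf p(e)=S_i$, and they contribute at least $2r-4$. This proves the claim. For $Z$, root the tree at a leaf of block $i$; for $w_j$, use the given root.

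(b) Call a vertex {\it forward} if it contains $q_j\bar q_j$ and no other leg of index $j$. Its coefficient is $\lesssim1/\<j\>$. Indeed $|\eta_j|\le1/\<j\>$, and up to errors of this size $U=U'+q_je^{\ii jx}$, with $U'$ independent of $q_j$. The contributions $\mp2\varepsilon|q_j|^2\|U'\|_0^2$ of the two quartic terms in (\ref{H}) then cancel.

Consider the path joining the leaves $q_j,\bar q_j$. Its indices are $\pm j+O(N)$, and all other indices are $O(N)$. If a vertex on the path is forward, we are done. Otherwise, call a subtree meeting the path diagonal if its two large legs have the form $q_{j_1}\bar q_{j_1}$. Joining a diagonal subtree to a nondiagonal one gives a nondiagonal one, while the whole tree is diagonal. Hence some bracket joins two nondiagonal subtrees. One of them is a generating function, and its divisor is at least $|j|-CN^2$.

(c) Terms containing $\eta$ are $\lesssim1/N$. The terms of weight $4$ of $\mathcal P$ give the stated values, by (\ref{asy}) and the cancellation in (b). By (K2) there are no terms $yq$, $ya$ or $yb$. It remains to bound the trees with two cubic vertices.

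If $q_j,\bar q_j$ lie on one vertex, it is forward. Otherwise the generating function has a leg of index $j$, and we show that it is forward or has divisor at least $cN$. For $q_{j_1}q_{j_2}\bar q_{j_3}$ with $j_1+j_2-j_3=j_0=O(L)$, we have
\[
j_1^2+j_2^2-j_3^2=-2(j_1-j_0)(j_2-j_0)+j_0^2 .
\]
This is at least $cN$ in modulus unless $j_3\in\{j_1,j_2\}$, which is the forward case. The monomials $q_{j_1}q_{j_2}q_{j_3}$, and those with a hyperbolic factor, are immediate.
\end{proof}

Suppose the actions are $O(\alpha_1)$ on the first block, and that $y$ and the other actions are $O(\alpha)$. By (\ref{asy}) and Lemma \ref{count}(b), for $|j|\ge N_i/4$ the frequency of the mode $j$ in (\ref{nf}) is
\begin{equation}\label{freq}
j^2+\xi_j+o(1/N_i).
\end{equation}
Here we also use that the trees with only $\eta$ vertices give $\eta_j+O(j^{-2}\log^CN)$.

Let $I^*$ be supported on $S_1$, with entries $(1+o(1))\alpha_1$; it is fixed in \S 5. Let $\mathsf c_i(I)z^{\ell^i}$ be the part of $Z(0,z)$ of charge $\ell^i$. Define
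\begin{equation}\label{fck}
f_i=\ell^i\cdot\nabla Z_0,\qquad c_i=\mathsf c_i,\qquad \kappa_i=\nabla^2Z_0[\ell^1,\ell^i]\quad(i=2,3).
\end{equation}
These are evaluated at $I=0$ if $i=1$, and at $I=I^*$ if $i=2,3$. By the description of the trees, they depend only on the $\xi_j$ with $|j|\le CN_i$, and not on the later blocks. We have
\begin{equation}\label{f}
f_i=\sum\ell^i_s\xi_{m_s}+o(1/N_i),\qquad \partial f_i/\partial\xi_{m_s}=\ell^i_s+o(1)\ \ (s\in S_i),\qquad |\kappa_i|\lesssim1/N_i ,
\end{equation}
and $\partial f_i/\partial\xi_j=o(1)$ for the other $|j|>N_i/4$.

\begin{lem}\label{deriv}
(a) Let $j_*=P_{\mu^i_+}(m)$. Then $f_i$ does not depend on $\xi_{j_*}$. If $|f_i|\le N_i^{-3}$, then
\[
\partial c_i/\partial\xi_{j_*}=(C_i+o(1))N_i^{2-2r},\qquad C_i\ne0 .
\]
(b) Let $i=2,3$, $s\in S_i$, and $j_{**}=m_s+m_{s_1}-m_{s_2}$, where $s_1\ne s_2$ and $\ell^1_{s_1}=\ell^1_{s_2}=1$. Then
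\[
|\partial f_i/\partial\xi_{j_{**}}|\lesssim\alpha_1^2(NN_i)^{-2},\qquad |\partial\kappa_i/\partial\xi_{j_{**}}|\asymp\alpha_1(NN_i)^{-2}.
\]
\end{lem}
\begin{proof}
Differentiate the first pass in $\eta_j$, restrict to $y=\zeta=a=b=0$, and average in $\theta$. The normal form has no term linear in the outside variables, so
\begin{equation}\label{FH}
\partial_{\eta_j}Z={\rm average}(|w_j|^2)+\{Z,G\},
\end{equation}
up to terms $O(N^{-R/2})$. Here $G$ is a sum of iterated brackets of generating functions, one of which is differentiated in $\eta_j$. Its trees contain the vertex $\eta_j$ and obey Lemma \ref{count}(a).

\step{Step 1. Leading terms of $w$.} At $\eta=0$, up to weight $R-3$ and errors $O(e^{-cL})$,
\[
\{w,Z\}=\ii\big(-w_{xx}+M_{\xi^0}w-\varepsilon|w|^2w+2\varepsilon\|w\|_0^2w\big).
\]
Extract the coefficient of $z^\mu$, for $\mu\in\{0,\pm1\}^{S_i}$ with $|\mu|\le r$. Only $H_0$ contributes to the bracket, and $\|w\|_0^2$ depends only on the actions. By Lemma \ref{count}(a), the products containing a factor $v$ are smaller than the others by a factor $N_i^{-1}$, up to logarithms. By induction on $|\mu|$, the coefficient is
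\[
N_i^{1-|\mu|}\big((-\varepsilon)^{(|\mu|-1)/2}t_\mu(\nu)e^{\ii P_\mu(m)x}+O(N^{-c})\big).
\]
In the same way, the coefficient of $z_sz_{s_1}\bar z_{s_2}$ in $w_{j_{**}}$ is $(\varepsilon+O(N^{-c}))/\big((m_s-m_{s_2})(m_{s_1}-m_{s_2})\big)$.

\step{Step 2. Proof of (a).} A tree containing $\eta_{j_*}$ has at least $r$ leaves of block $i$ on each side of that vertex. So it does not contribute to $f_i$.

The coefficient of $z^{\ell^i}$ in $|w_{j_*}|^2$ is the product of the coefficient of $z^{\mu^i_+}$ and the conjugate coefficient of $z^{\mu^i_-}$. By Step 1 and (S3), it is $(C_i+o(1))N_i^{2-2r}$. Further factors $\eta$ or $I^*$ do not affect this, by Lemma \ref{count}(a).

Each monomial of $G$ has at least $2r$ factors from block $i$. So in $\{Z,G\}$ only the terms of $Z$ with at most two such factors matter. Those of $Z_0$ contribute $\lesssim|f_i|N_i^{4-2r}$. The others have a nonzero charge on $S_1$ and contribute $\lesssim\alpha_1^rN_i^{4-2r}$. Both are $o(N_i^{2-2r})$.

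\step{Step 3. Proof of (b).} Consider the monomials of $w_{j_{**}}$ with at most two factors from the higher blocks. They have charge $e_s+e_{s_1}-e_{s_2}$ modulo $\Gamma$. By (\ref{div}) their coefficients are $\lesssim(NN_i)^{-1}$. The relevant part of the average of $|w_{j_{**}}|^2$ is therefore $C'I_sI_{s_1}I_{s_2}$, with $C'\asymp(NN_i)^{-2}$, plus terms of higher degree in the first block with coefficients $\lesssim(NN_i)^{-2}$. The relevant part of $\{Z,G\}$ has degree at least $4r-2$ in the first block. It contributes $\lesssim\alpha_1^r\le X^{-9}$. Now apply (\ref{fck}).
\end{proof}

\section{The measure of the set of good multipliers}
We condition on the $\xi_j$ with $|j|\le N/4$, keeping $\xi^0$ and $\cT^0$ fixed.

Suppose $f_1\in[1,2]\alpha_1/N$. By Lemma \ref{count}(c), there is a unique $I^*$ of the form $I_s^*=\alpha_1+J\ell_s^1$ on $S_1$, with $J=o(\alpha_1)$, at which $\ell^1\cdot\nabla Z_0=0$. Put
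\[
\mathsf t=\nabla^2Z_0(I^*)[\ell^1,\ell^1]=2r\varepsilon+o(1),\qquad \lambda^2=2|\mathsf t\,c_1|\prod_{s\in S_1}(I_s^*)^{1/2}.
\]

\begin{thm}\label{select}
With probability at least $c_0>0$, independent of $N$ and of $\cT^0$ in its class, there are candidates such that
\begin{gather}
f_1\in[1,2]\,\alpha_1/N,\qquad f_2\in[1,2]\,\lambda,\qquad f_3\in[1,2]\,X^{-6-4\beta},\label{g1}\\
|c_i|\ge N_i^{1-2r}/\log N,\qquad |\kappa_i|\ge\alpha_1N^{-2}N_i^{-3}/\log N,\label{g2}\\
|\fc(\xi_{m_s}-\xi_{m_{s'}})-\xi_j+\xi_{j'}|\ge c/N_i\quad\mbox{for every pair.}\label{g3}
\end{gather}
In (\ref{g3}), $i$ is the lower of the blocks of $s$ and $s'$.
\end{thm}
\begin{proof}
Choose the blocks in order. At step $i$, condition on the $\xi_j$ with $|j|\le N_i/4$; this determines the earlier blocks. Let $[\varsigma,2\varsigma]$ be the window for $f_i$ in (\ref{g1}). By (\ref{g2}) for $i=1$ and Lemma \ref{count}(a),
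\begin{equation}\label{lam}
X^{-6-3\beta}\le\lambda\le N^3X^{-6-3\beta}.
\end{equation}
So for large $r$ the number of candidates exceeds $1/(\varsigma N_i)$. For a pair with $s,s'$ in different blocks, (\ref{g3}) is automatic, since one term dominates.

\step{Step 1. One candidate.} By (S4), the form $\sum\ell^i_s\xi_{m_s}$ vanishes at an interior point of the range of the variables $N_i\xi_{m_s}$. Fix such a point. Extend it to the modes of the pairs in block $i$ so that no form in (\ref{g3}) vanishes. Confine all these variables, except one $\xi_{m_s}$, to small fixed windows around this point. By (\ref{f}), as $\xi_{m_s}$ varies, $f_i$ crosses its window with slope $\pm1+o(1)$, and (\ref{g3}) holds there. Thus (\ref{g1}) and (\ref{g3}) hold with probability at least $c\varsigma N_i$.

Vary $\xi_{j_*}$ and use Lemma \ref{deriv}(a). The event that $f_i$ is in its window and $c_i$ violates (\ref{g2}) has probability $O(\varsigma N_i/\log N)$. The same bound holds for $\kappa_i$. Indeed $|\partial\kappa_i/\partial\xi_{m_s}|\lesssim1$, so by (\ref{f}) and Lemma \ref{deriv}(b) the map
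\[
(\xi_{m_s},\xi_{j_{**}})\mapsto(f_i,\kappa_i)
\]
has Jacobian of modulus $\asymp\alpha_1(NN_i)^{-2}$. The same is true of any average of its Jacobian matrices, so the map is injective. Hence each candidate succeeds with probability between $c\varsigma N_i$ and $C\varsigma N_i$.

\step{Step 2. Two candidates.} Each of two distinct candidates has a mode that the other lacks. In these two variables, the Jacobian matrix of their detunings $f_i$ is ${\rm diag}(\pm1,\pm1)+o(1)$. So both succeed with probability at most $C(\varsigma N_i)^2$. If $Y$ is the number of successful candidates, then $\mathbb EY\ge c$ and
\[
\mathbb P(Y>0)\ge(\mathbb EY)^2/\mathbb E(Y^2)\ge c .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{A}}
In \S\S 6.1--6.4 we fix candidates as in Theorem \ref{select}. By (\ref{amp}), (\ref{f}), (\ref{g2}) and (\ref{lam}),
\begin{equation}\label{sizes}
\alpha\ll f_3\ll\lambda,\qquad X^{-3-\beta}\le|\kappa_i|\le X^{-1/4},\qquad X^3\lambda\le X^{-3-2\beta}.
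\end{equation}

\subsection{The reduced system}
Write $z_s=\sqrt{I_s}e^{\ii\varphi_s}$, $\phi_i=\ell^i\cdot\varphi$ and $I=I^0+\sum J_i\ell^i$. The flow of $Z$ preserves $y$ and $I^0$, and $(J,\phi)$ are canonical variables. We assume that $|y|\le2\alpha/N$, and that $I^0$ is within $2\alpha/N$ of $I^*$ on $S_1$ and of $\alpha$ on $S_2\cup S_3$. We work in the region
\begin{equation}\label{region}
J_1=O(\lambda),\qquad |J_2|\le\alpha/2,\qquad -(1-\delta_1/2)\alpha\le J_3\le\alpha/2 .
\end{equation}

Split $Z=Z_1+F_2+F_3$. Here $F_3$ contains the terms depending on $\phi_3$, and $F_2$ the remaining terms depending on $\phi_2$. After shifting the angles by constants,
\begin{equation}\label{F}
F_i=\epsilon_i\big(\cos\phi_i+o(\kappa_i)\big),\qquad \epsilon_i=2|c_i|\prod_{s\in S_i}I_s^{1/2},
\end{equation}
with derivatives in $(J_1/\lambda,\phi)$. Indeed, by Lemma \ref{count}(a) and (\ref{g2}), the variation of $\mathsf c_i$ and the harmonics in $\phi_1$ give a relative error $\lesssim X^3(\lambda+\alpha_1^r)=o(\kappa_i)$. The remaining harmonics are $\lesssim\alpha^{2r}$. Since $N_2\asymp N_3^{1/3}$, the same bounds give $\epsilon_3=o(\kappa_2\epsilon_2)$.

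Put $\bx=(\mathsf tJ_1/\lambda,\phi_1)$ and $\sJ_i=\kappa_iJ_i/\lambda$ for $i=2,3$. As a function of $\bx$, $Z_1$ has a saddle near $\bx=0$, with critical value $h$. In every $C^k$ norm in $\bx$,
\[
\se:=\mathsf t\lambda^{-2}(Z_1-h)=\tfrac12\bx_1^2+\cos\bx_2-1+o(1).
\]
This follows from $\ell^1\cdot\nabla Z_0(I^*)=0$, from $\alpha\ll\lambda$, and from the relative error $\lesssim N^3\alpha_1$ in $\mathsf c_1$. Let $\mathsf d$ be the distance from $\bx$ to the saddle, and let $\mathsf p$ be the first component of $\bx$ minus that of the saddle. The harmonics of $\partial_{J_i}Z_1$ are $\lesssim N^3\lambda^2=o(\kappa_i\lambda)$. Therefore
\[
\hat\omega_i:=\lambda^{-1}\partial_{J_i}h=(1+o(1))f_i/\lambda,\qquad \partial_{\sJ_i}\se=\mathsf p+o(\mathsf d),
\]
where the last error is also $o(1)$ in $C^k$.

Let $\fa_i=\kappa_i\epsilon_i/\lambda^2$, and let $\fa$ be the value of $|\fa_2|$ at $J=0$. Then $\fa\le X^{-5r}$ and $\fa_3=o(\fa)$. In the time $\lambda t$, the equations of $Z$ are
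\begin{equation}\label{red}
\begin{aligned}
\dot\bx&=(-\partial_{\bx_2}\se,\ \partial_{\bx_1}\se)+o(\fa),\\
\dot\sJ_i&=\fa_i(\sin\phi_i+o(\kappa_i)),\\
\dot\phi_i&=\hat\omega_i+\mathsf t^{-1}\kappa_i\,\partial_{\sJ_i}\se+O(X^{Cp}\fa),\qquad i=2,3 .
\end{aligned}
\end{equation}
The errors hold in $C^1$ with respect to $(\bx,\phi)$. A derivative in $\sJ$ costs at most $X^{Cp}$, and $X^{Cp}\le\fa^{-1/10}$ for large $r$.

\subsection{The new KAM torus}
\begin{thm}\label{torus}
$H_\xi$ has a KAM torus $\cT'$ with $\mathfrak h+1$ hyperbolic pairs. On it the outside variables are $O(\varrho^9)$, and $(J,\phi_1)$ is within $X^{Cp}\alpha^r$ of the saddle with $J_2=J_3=0$, for some $y,I^0$ as in \S 6.1.
\end{thm}
\begin{proof}
\step{Step 1. Preparation.} Fix $s_0\in S_1$. Use the angles $\phi_1$ and $\vartheta=(\theta,(\varphi_s)_{s\ne s_0})$, with conjugate actions $J_1$ and $\by$. Let $\mathcal O$ be the ball of radius $c\alpha/N$ about the value of $\by$ given by $y=0$, $I^*$ and $\alpha$.

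A symplectic chart $(a_0,b_0)$ at the saddle brings $Z_1$ to $h(\by)+\Lambda_0(\by)a_0b_0$ plus cubic terms, with $\Lambda_0\asymp\lambda$. Its radius is $X^{-Cp}$ and its derivatives are $O(X^{Cp})$.

At $a_0=b_0=0$, each pair forms a separate $2\times2$ Hermitian block. Discard for a moment its harmonics in $\phi_2,\phi_3$. It then has constant coefficients in the frame rotating with $\fc(\varphi_s-\varphi_{s'})$. By (\ref{freq}) and (\ref{g3}), its diagonal entries differ by at least $c/N_i$. The off-diagonal entry is $\lesssim\alpha_1^2$ if both labels are in $S_1$, and $\lesssim\alpha$ otherwise. Its derivative in $\by$ is $\lesssim\alpha_1$. We diagonalize the block and return to the fixed frame. The frequencies change by $o(1/N)$ in $C^1$.

The harmonics in $\phi_2,\phi_3$ are $O(X^{Cp}\alpha^r)$. We remove them, up to degree two in $(\zeta,a,b,a_0,b_0)$, by a bounded number of averaging steps. Only bounded harmonics occur. Since $f_2/f_3\to\infty$, all divisors are at least $f_3/2$. We arrive at
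\[
h(\by)+\sum\Omega_j(\by)|\zeta_j|^2+\sum_{i=0}^{\mathfrak h}\Lambda_i(\by)a_ib_i+O\big(X^{Cp}\|(\zeta,a,b,a_0,b_0)\|^3\big)+O(X^{Cp}\varrho^{30}).
\]
At $\zeta=a=b=0$, these changes of variables preserve $y$, and $I$ modulo $\ell^1,\ell^2,\ell^3$.

\step{Step 2. KAM.} Expand about $\by\in\mathcal O$ and apply Lemma \ref{kam}, with radius $\varrho^{10}$ and $\gamma=\alpha X^{-4}$. The size of the perturbation is $O(X^{Cp}\varrho^{10})$. Let $\omega_*,\Omega_*$ be the final frequencies. By Lemma \ref{count}(c),
\[
\nabla^2h={\rm diag}(\mathsf A,\mathsf A')+O(N^{-1/5}).
\]
Here $\mathsf A'$ is the nondegenerate form $\varepsilon|\cdot|^2$ on $\R^S/\R\ell^1$. The derivatives of $\Omega_j$ are $O(N^{-1/5})$ in the new actions, and $\lesssim1$ in $y$.

Write $k=(k^\theta,k^\varphi)$, and let $|l|\le2$. Suppose that $k^\varphi\ne0$, or that $|k^\theta|$ exceeds a suitable power of $\log N$. Then $k\cdot\omega_*+l\cdot\Omega_*$ increases at a rate at least $c$ along a fixed direction. For the remaining $k$, the bounds we need follow from (\ref{dio}), because the frequencies have moved by $\lesssim1/N$.

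For each $k$, momentum conservation leaves $O(X^2\<k\>)$ divisors in Lemma \ref{kam} that can be small. With $\tau$ large, they exclude a fraction $O(\gamma X^2N/\alpha)=o(1)$ of $\mathcal O$. The same estimate applies to the conditions (K3), with their summable weights. So a set of parameters of positive measure remains.

\step{Step 3. Verification of Definition \ref{def}.} All the transformations respect mass and momentum, which gives (K1). One more homological equation removes the terms linear in both the actions and the normal variables. Another removes the dependence on $\vartheta$ of the terms quadratic in the actions. For large $|j|$, the vector $\partial_{q_j}U$ has changed by $o(1)$. It remains to see that the new twist matrix is invertible.

The tori depend in a Lipschitz way on the parameter. Choose a density point at which the embedding $v_*$ and $\omega_*$ are differentiable, and let $\partial$ be any parameter derivative. Then
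\[
\partial v_*(\vartheta+\omega_*t)+t\,\partial_\vartheta v_*(\vartheta+\omega_*t)\,\partial\omega_*
\]
solves the linearized equation. By the form of (K2), $\partial\omega_*$ lies in the range of the twist matrix. These vectors span the whole space, since $\nabla^2h$ is invertible.
\end{proof}

\subsection{An arc in the unstable manifold}
Let $T_*=\varrho^{-1/10}$. Consider (\ref{nf}) on the set where the outside variables are at most $\varrho$, and cut off its nonlinear terms. With $y$ measured in units of $1/N$, these terms have Lipschitz constant $o(1)$, while $\Lambda_i\ge1/\mathsf C$. The derivatives of $\dot a$ with respect to the other variables are $\lesssim\varrho$.

The Lyapunov--Perron construction (see \cite{VI}) gives a $C^1$ center-stable manifold. It is a graph expressing $a$ in terms of the other variables, of size $O(N\varrho^2)$ and slope $\lesssim N\varrho$. It is locally invariant. It contains every orbit that stays in this set for all positive time, in particular $\cT'$.

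Fix a point of $\cT'$. In the KAM chart, its local unstable manifold is a graph over $|(a,a_0)|\le\varrho^{12}$. The slope is $O(X^{Cp})$ in the angles and $O(\varrho^2)$ in the other variables. It meets the center-stable manifold in a $C^1$ arc $\mathcal C_0\subset W^u(\cT')$, parametrized by $|a_0|\le\varrho^{13}$.

Let $\mathbf r$ collect $y$, $\zeta$, $b$, and $I$ modulo $\ell^1,\ell^2,\ell^3$. The two modes of a pair have comparable size. Giving them equal weights, we get an equivalent norm of $\zeta$ that the quadratic terms of (\ref{nf}) conserve. Those terms contract $b$. All other terms in $\dot{\mathbf r}$ are $O(N\varrho^2)$, with derivatives $O(X^{Cp}\varrho)$. The mass of each block is also conserved by $Z$. Hence, for $t\le T_*$, the orbits of $\mathcal C_0$ stay in the domain, and $\mathbf r$ moves by at most $\varrho^{3/2}$.

The angles other than $\phi_1,\phi_2,\phi_3$ enter the equations only through terms $O(N\varrho^2)$. Denote by a prime the derivative along the arc at fixed time, and put
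\[
\sM(t)=\sup_{0\le t'\le t}\big(|\bx'|+|\phi'|+\fa^{-1/2}|\sJ'|\big)(t').
\]
Integrating the variational equations for $\mathbf r'$ and for the other angles gives $|\mathbf r'|\le X^{Cp}\varrho\,T_*^2\,\sM$. We conclude that, in the region (\ref{region}) and for $t\le T_*$, {\it these orbits satisfy (\ref{red}) with an extra error $O(\varrho^{1/2})$, whose derivative along the arc is $O(\varrho^{1/2}\sM)$.} Both are absorbed in the errors below.

\subsection{The diffusing orbit}
\begin{thm}\label{drift}
Some orbit of $\mathcal C_0$ reaches $J_3=-(1-\delta_1)\alpha$ before time $T_*$. Until then it satisfies (\ref{region}) and $J_3\le o(\alpha)$.
\end{thm}
\begin{proof}
We use the time $\lambda t$. Choose Morse coordinates with $\se=x_+x_-$ in a box $\mathcal B=\{|x_\pm|\le\rho\}$ about the saddle. The constant $\rho$ is small and fixed, and the $O(\cdot)$ below do not depend on it. The upper separatrix leaves $\mathcal B$ through $x_+=\rho$ and returns through $x_-=\rho$. Put $T_0=\log^2N$ and $T_1=100\lambda/f_3$, so that $T_0\ll T_1\le X^{1/5}$.

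We will keep $J_2=o(\alpha)$. Then (\ref{red}) gives, in $C^1$ with respect to $(\bx,\phi)$,
\begin{equation}\label{e}
\dot\se=\fa_2\,\mathsf p\sin\phi_2+o(\fa).
\end{equation}
In $\mathcal B$ we have $\dot x_\pm=\pm\mathsf r\,x_\pm+O(\fa)$, where $\mathsf r=1+O(\rho)$. The variational equations give
\begin{equation}\label{var}
\dot x_\pm'=\pm\mathsf r\,x'_\pm+O(|x_\pm|+\fa)\sM,\qquad \dot\se'=O(\fa\sM),\qquad |\dot\phi'|+\fa^{-1/2}|\dot\sJ'|=O(X^{-1/4}\sM).
\end{equation}
The last two estimates also hold along the separatrix.

\step{Step 1. A long stay in $\mathcal B$.} Suppose an orbit stays in $\mathcal B$ for a time $T\in[T_0,T_1]$. Counting time from its entry,
\begin{equation}\label{stay}
|x_-(t)|\le\rho e^{-t/2}+C\fa,\qquad |x_+(t)|\le\rho e^{-(T-t)/2}+C\fa .
\end{equation}
Suppose also that $|x_+'|\ge C_1\fa\,\sM$ at entry, where $C_1$ is a large constant. By (\ref{var}),
\[
\sM(t)\le C\sM(0)+C\sup_{[0,t]}|x_+'| .
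\]
For $t\le T_0/2$ we have $x_+=O(\fa)$, so $x'_+$ keeps its sign and grows at rate at least $1/2$. By time $T_0/2$ it is much larger than $\sM(0)$. From then on $\sM\le C|x_+'|$, and the growth continues because $\rho$ is small. In particular $\int_0^T\sM\,dt\le C|x'_+(T)|$.

Suppose the orbit exits through $x_+=\rho$. Scale the derivative so that $x_+'=\dot x_+$ at the exit. Then (\ref{var}) and (\ref{stay}) give, at the exit,
\begin{equation}\label{cone}
\se=O(\rho\fa),\qquad \sM=O(\rho),\qquad \bx'=\dot\bx+o(1),\qquad \phi_2',\phi_3'=o(1),\qquad \se'=O(\rho\fa).
\end{equation}
The exit time has derivative $-1$. So the exit values of $\phi_i$ have derivatives $-\hat\omega_i+o(1)$ along the arc. Since $\hat\omega_2\asymp1$ and $\hat\omega_3=o(1)$,
\begin{equation}\label{slope}
\mbox{the exit value of $\phi_2$ is monotone, and}\quad d\phi_3/d\phi_2=o(1).
\end{equation}

\step{Step 2. One turn.} After such an exit, the orbit follows the separatrix, on which $\mathsf p=2/\cosh t$, up to $o(1)$. It enters $\mathcal B$ transversally through $x_-=\rho$ after a bounded time $2t_\rho+o(1)$. Let $\psi$ be the exit value of $\phi_2$ plus $\hat\omega_2t_\rho$. Let $\mathsf m=2\pi/\cosh(\pi\hat\omega_2/2)$, which is bounded below.

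During the turn, $\bx'=\dot\bx+o(1)$ and $\phi_2'=o(1)$. Integrate (\ref{e}) and its derivative, using (\ref{cone}). At the entry we find
\[
\se=\fa_2\big(\mathsf m\sin\psi+O(\rho)\big),\qquad \se'=-\fa_2\big(\hat\omega_2\mathsf m\cos\psi+O(\rho)\big),\qquad \sM=O(1).
\]

Take an arc on which $\psi$ runs through $[-\pi/4,\pi/4]$ modulo $2\pi$. Its endpoints enter with $x_+=\se/\rho$ of opposite signs and of size at least $c\fa/\rho$. So they leave $\mathcal B$ through opposite faces, in a time less than $T_0$. Exits are transversal. By connectedness, there is a subarc that exits through $x_+=\rho$, on which the length of the stay runs from $T_0$ to $T_1$.

On this subarc $x_+=O(\fa)$ at entry, by (\ref{stay}). From $\se'=\rho x_+'+x_+x_-'$ we get $|x_+'|\ge c\fa/\rho$. For small $\rho$, Step 1 applies again.

\step{Step 3. Choice of the phases.} By (\ref{slope}), the previous exit value of $\phi_3$ varies by $o(1)$ on our arc. The new one exceeds it by $Tf_3/\lambda+o(1)$, so it sweeps an interval of length more than $20$. By (\ref{slope}) again, we can pass to a subarc on which the new $\psi$ runs through $[-\pi/4,\pi/4]$ modulo $2\pi$, while
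\[
\sin\phi_3={\rm sign}(\kappa_3\mathsf t)+o(1)
\]
at the exit. Thus Steps 2 and 3 can be repeated.

To start, note that $\mathcal C_0\subset\mathcal B$ and that $\sM(0)\le X^{Cp}|x_+'|$ on it. Its middle point stays in $\mathcal B$ forever. Consider the connected set of points around it that stay at least until $T_0$. By Step 1, $x_+(T_0)$ is monotone there, with derivative at least $X^{-Cp}e^{T_0/2}\gg\varrho^{-13}$ with respect to $a_0$. So one end of this set exits through $x_+=\rho$ at time $T_0$. Between that end and the middle point, the length of the stay runs from $T_0$ to $T_1$. Step 3 applies.

\step{Step 4. The drift.} Let $\tilde\sJ=\sJ_3+\fa_3\cos\phi_3/\hat\omega_3$. By (\ref{red}),
\[
\frac{d\tilde\sJ}{dt}=-\frac{\fa_3\kappa_3}{\mathsf t\,\hat\omega_3}\big(\mathsf p\sin\phi_3+o(\mathsf d)+o(\hat\omega_3)\big).
\]
On a turn, $\int\mathsf p\,dt=2\pi+O(\rho)$ and $\phi_3$ is constant up to $o(1)$. On a stay, $\int\mathsf d\,dt=O(\rho)$ by (\ref{stay}), and the length is $O(1/\hat\omega_3)$. Hence each cycle decreases $\lambda\tilde\sJ/\kappa_3$ by
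\[
\frac{|\kappa_3|\epsilon_3}{|\mathsf t|f_3}\,(2\pi+O(\rho)).
\]
This quantity differs from $J_3$ by $O(\epsilon_3/f_3)=o(\alpha)$, and it varies by $o(\alpha)$ within a cycle.

The value of $Z$ is conserved up to $\varrho^{1/3}$, and $\se=O(\fa T_1)$ throughout. So $h$ is constant up to $o(\alpha f_3)$. This gives $J_2=O(\alpha f_3/f_2)=o(\alpha)$, as required. Thus (\ref{region}) holds until some orbit reaches the target. This takes at most $1/\min\epsilon_3\le X^{(2p+3)r}$ cycles, and the total time is less than $T_*$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $u$ be the orbit of Theorem \ref{drift}, with the arrival time moved to $0$. By (\ref{amp}), the third block has $H^p$ norm $2K+o(1)$ on $\cT'$. Its norm is at most $2K+o(1)$ along $u$, since it is an increasing function of $J_3$. By (S4), at time $0$ its square is at most $12K^2\delta_1+o(1)<(\delta/4)^2$.

The first two blocks are $o(1)$ in $H^p$, and all three are $o(1)$ in $H^1$. The part of $\cT^0$ at frequencies above $N/4$ is $o(1)$ in $H^p$. By (\ref{phys}), Theorem \ref{A} therefore holds for $\cT^0$ in place of $\cT$, with $\delta/2$ and $3K$ in place of $\delta$ and $4K$.

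It remains to remove the reference torus. It suffices to treat rational $K,\delta$ and one class $\mathsf C$. By Lemma \ref{chart}, the tori of this class, for all multipliers, form a bounded set in $H^{p+1}$. So they split into finitely many families of Hausdorff diameter less than $\delta/2$ in $H^p$. Fix one family.

Partition the range of $(\xi_j)_{|j|\le N/4}$ into finitely many cubes of side at most $e^{-N}$. For each cube choose, if possible, a multiplier $\xi^0$ over it that has a torus $\cT^0$ in the family. Let $\mathcal E_N$ be the event that no such choice exists for the cube of $\xi$, or that Theorem \ref{select} succeeds for it. This event depends only on the $\xi_j$ with $|j|\le CN_3$. Its conditional probability given $(\xi_j)_{|j|\le N/4}$ is at least $c_0$.

Take a sufficiently lacunary sequence of $N$. By L\'evy's conditional Borel--Cantelli lemma, almost every $\xi$ belongs to infinitely many $\mathcal E_N$. If $H_\xi$ has a torus $\cT$ in the family, then a reference torus exists for every $N$, and it is within $\delta/2$ of $\cT$. This proves Theorem \ref{A}.\hfill$\square$

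\section{Proof of Theorem \ref{B} and Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{B}]
Use the chart (\ref{U}) of $\cT$ and the norm $\|\cdot\|_1+\epsilon_0\|\cdot\|_p$. The chart and the nonlinear terms are analytic in this norm, uniformly in $\epsilon_0$. The linear flow in (K2) grows at most linearly in $(\theta,y,q)$.

Let $c<\min\Lambda_i$ be a rate at which $u$ converges to $\cT$, and fix a small neighborhood of $\cT$. Let $u^\flat$ be a solution that stays in it for $t\le0$, and let $a^*\in\R^{\mathfrak h}$ be small. Apply the contraction principle to the Lyapunov--Perron equation for differences, with weight $e^{-ct}$. It gives a unique solution $\mathcal F(u^\flat,a^*)$ within $C|a^*|e^{ct}$ of $u^\flat$ for $t\le0$, whose $a$ coordinate at time $0$ exceeds that of $u^\flat$ by $a^*$.

The same estimate with weight $e^{-ct/2}$ compares two base solutions. The two differences are then at distance at most
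\[
C\sup_{t\le0}e^{ct/2}\,{\rm dist}(u^\flat_1(t),u_2^\flat(t))
\]
at time $0$. So $\mathcal F(u^\flat,a^*)(0)$ is continuous under locally uniform convergence of $u^\flat$.

For $t^*$ very negative, $u(t^*+\cdot)=\mathcal F(v,a^*)$, where $v$ is a solution on $\cT$ and $C|a^*|<\delta/2$. Take $\epsilon_0$ so small that $4K\epsilon_0$ is well inside our neighborhood. Apply Theorem \ref{A} with $\delta\to0$. We get tori $\cT'_k$ and solutions $u_k\in W^u(\cT'_k)$ that stay in the neighborhood for $t\le0$. Along a subsequence, $u_k(0)$ converges in $H^p$ to a point of $\cT$.

The flow on $\cT$ is minimal. Hence there is $t_1\le0$ such that, for large $k$, $u_k(t_1)$ is as close to $v(0)$ as we wish. Put
\[
\tilde u(t)=\mathcal F(u_k(t_1+\cdot),a^*)(t-t^*).
\]
Then $\tilde u\in W^u(\cT'_k)$, and $d_1(\tilde u(t),\cT)<\delta$ for $t\le t^*$. Moreover $\tilde u(t^*)$ is arbitrarily close to $u(t^*)$ in $H^p$. Continuity of the flow on $[t^*,0]$ finishes the proof.
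\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $u_j(t)\mapsto\bar u_j(-t)$ preserves solutions and the set of KAM tori. So we may prove the statement for $t\to-\infty$.

Let $\cT_0=\cT$, let $u^{(0)}$ be the solution through $v$, and put $t_0=0$, $\rho_0=\delta/2$. We construct KAM tori $\cT_k$, solutions $u^{(k)}\in W^u(\cT_k)$, times $t_k$ and radii $\rho_k$ such that:

(i) $\|u^{(k)}(0)-u^{(k-1)}(0)\|_p<2^{-k-1}\delta$;

(ii) $\sup_{t\le t_i}d_1(u^{(k)}(t),\cT_i)<\rho_i$ for all $i\le k$;

(iii) every function within $H^1$ distance $\rho_k$ of $\cT_k$ has $H^p$ norm at least $k$.

Suppose these are known up to $k$. The torus $\cT_k$ is the limit set of $u^{(k)}$, so it lies in each of the neighborhoods in (ii), with a positive margin. Apply Theorem \ref{B} to $u^{(k)}$, with $K=k+2$ and a tolerance smaller than all these margins. This gives $\cT_{k+1}$ and $u^{(k+1)}$ satisfying (i), and (ii) for $i\le k$.

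The torus $\cT_{k+1}$ is compact in $H^p$. So a fixed finite set of Fourier modes carries $H^p$ norm greater than $k+1$ at each of its points. This gives $\rho_{k+1}$. Finally choose $t_{k+1}$ so negative that (ii) holds for $i=k+1$.

By (i), the data $u^{(k)}(0)$ converge in $H^p$ to a point within $\delta$ of $v$. Let $u$ be the corresponding solution. By continuity of the flow, $d_1(u(t),\cT_i)\le\rho_i$ for all $t\le t_i$ and all $i$. For $i=0$ this is the bound in $H^1$. By (iii), $\|u(t)\|_p\ge i$ for all $t\le t_i$.
\end{proof}

\section{Appendix: technical lemmas}
\begin{proof}[Proof of Lemma \ref{arith}]
\step{Step 1. Algebra.} Write the two entries of each couple as $\mathsf u_t\pm\mathsf v_t$. The equations of one block become $\sum\mathsf v_t=\sum\mathsf u_t\mathsf v_t=0$. The element $\mathsf v_1$ is prime in the coordinate ring, and inverting it gives a localized polynomial ring. The same holds for the product of the three blocks. So $\mathcal X$ is rational, and its coordinate ring is factorial by Nagata's criterion. The form $P_\mu$ vanishes on $\mathcal X$ only for $\mu\in\Gamma$.

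Suppose $E_\mu$ agrees on $\mathcal X$ with a form of rank at most $2$. After subtracting a combination of the $\ell^i$ from $\mu$, the diagonal form $E_\mu$ has rank at most $2$ on the space $\{P_{\ell^i}=0,\ i=1,2,3\}$. This space has codimension $3$, so $\mu$ has at most $8$ nonzero entries. Any $8$ coordinates are independent on it. Hence, modulo $\Gamma$, $\mu$ has at most two nonzero entries. We draw three consequences.

First, if $E_\mu=P_\mu^2$ on $\mathcal X$, then $\mu\in\Gamma$ or $\mu\in e_s+\Gamma$.

Secondly, suppose $\sum\mu_s=2$ and $2E_\mu-P_\mu^2$ is a square in $\mathbb Q(\mathcal X)$. It is then the square of a linear form. So $E_\mu$ is nonnegative of rank at most $2$, and $\mu\in e_s+e_{s'}+\Gamma$. The first system in (S2) then forces $\{j,j'\}=\{m_s,m_{s'}\}$. In general, a solution of that system makes $2E_\mu-P_\mu^2=(j-j')^2$ a square.

Thirdly, suppose $\sum\mu_s=0$, $\mu\notin\Gamma$, and $E_\mu$ vanishes on $\mathcal X\cap\{P_\mu=0\}$. Then $P_\mu$ divides $E_\mu$, so $\mu\in\fc(e_s-e_{s'})+\Gamma$ with $\fc\ge1$. The second system in (S2) then gives (\ref{pair}), since $\fc=1$ would force $j=m_s$. In general, a solution of that system makes $P_\mu(m)$ divide $E_\mu(m)$.

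For every other $\mu\notin\Gamma$ with $\sum\mu_s=0$, take a smooth algebraic point of $\mathcal X$ with $P_\mu=0\ne E_\mu$. For a large prime $\pi_\mu$ that splits in its field of definition, this gives a $\pi_\mu$-adic integer point with $P_\mu\equiv0\not\equiv E_\mu$ modulo $\pi_\mu$. Use distinct primes for distinct $\mu$.

\step{Step 2. The conditions (S3) and (S4).} By induction, $t_\mu=0$ unless $\sum\mu_s=1$. If $\sum\mu_s=1$, evaluate $t_\mu$ at the point with $m_s=1$ where $\mu_s=1$, and $m_s=0$ where $\mu_s=-1$. Every denominator equals $-k(k+1)$ for some $k\ge1$, and every term has the same number of denominators. So $t_\mu\not\equiv0$. The $r$ variables on which $t_{\mu^i_\pm}$ depends are independent on $\mathcal X$, so $t_{\mu^i_\pm}$ does not vanish identically on $\mathcal X$.

For (S4), let $t>0$ be small. On the labels with $\ell^i_s=-1$, take the values $1$ and $-1$, each $(r-1)/2$ times, and one value $t/(r-2)$. On the other labels, take $r-2$ values equal to $t$. The two equations determine the last two values, which are close to $\pm\sqrt{(r-1)/2}$. As $t\to0$, the ratio in (S4) tends to $1$. The last inequality in (S4) holds for large $r$, because $p>1$.

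\step{Step 3. An integer point.} We use Hilbert's irreducibility theorem with weak approximation \cite[\S 3.5]{Se}. It states that on a smooth rational variety over $\mathbb Q$, the rational points outside a given thin set are dense in the product of the real points and finitely many sets of $\pi$-adic points. Choose such a point close to those of Steps 1 and 2. We require that it avoid the zeros of the finitely many nonzero functions above, and that every nonsquare function $2E_\mu-P_\mu^2$ take a nonsquare value at it.

Multiply it by an integer prime to the $\pi_\mu$ to obtain $\nu$. A nonsquare integer is a nonresidue modulo some prime. So all the nonvanishing, nonsquare and nondivisibility properties can be read modulo a single integer $\mathfrak q$.
\end{proof}

The last lemma is P\"oschel's theorem \cite[Theorem A]{P1}, stated in terms of the final frequencies as in \cite{BB}, with finitely many hyperbolic pairs added. On the domain $|{\rm Im}\,\theta|<s$, $|y|<\rho^2$, $\|(q,a,b)\|<\rho$, vector fields and maps are measured with weight $1$ on $\theta$, $\rho^{-2}$ on $y$, and $\rho^{-1}$ on $(q,a,b)$.

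\begin{lem}\label{kam}
Let $H=\omega\cdot y+\sum\Omega_j|q_j|^2+\sum\Lambda_ia_ib_i+P$ be real analytic on this domain, and commute with a mass and a momentum of the form (K1). Suppose it depends on a parameter in a ball. Assume that the frequencies have Lipschitz constant at most $1/\gamma$ in the supremum norm, and that the $\Lambda_i$ and their gaps are at least $\gamma$. Assume that $X_P$ and its Lipschitz constant are at most $\epsilon\le\gamma^4$. Let $\gamma$ be small in terms of $s,\tau$ and the numbers of angles and hyperbolic pairs.

Then there are frequencies $\omega_*,\Omega_*,\Lambda_*$, within $C\epsilon\gamma^{-2}$ of the given ones in Lipschitz norm, with the following property. Suppose that, at some parameter,
\[
|k\cdot\omega_*+l\cdot\Omega_*|\ge\gamma\<k\>^{-\tau}\qquad\mbox{whenever}\quad k\ne0,\quad |l|\le2,\quad k\cdot\bj+\sum jl_j=0 .
\]
Then an analytic symplectic map, defined for $(s/2,\rho/2)$, brings $H$ to the normal form with the final frequencies, up to terms of weight at least $3$. It preserves mass and momentum, is Lipschitz in the parameter, and is within $C\epsilon\gamma^{-2}$ of the identity. Its $\theta$ component depends only on $\theta$.
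\end{lem}
\begin{proof}
In the iteration of \cite{P1}, the form of the normal frequencies is used only to solve the homological equation and to estimate measures. The latter is not part of this lemma, so we check the former.

A monomial of weight at most $2$ whose hyperbolic part is neither $1$ nor some $a_ib_i$ has a divisor with real part at least $\gamma/2$. For the other monomials with $k=0$, conservation of mass and momentum leaves only $1$, $y_i$, $|q_j|^2$ and $a_ib_i$. These go into the normal form. For $k\ne0$, the divisors are those of the hypothesis.

By momentum conservation, the $k$-th Fourier coefficient of the quadratic part in $q$ is supported on one diagonal and one antidiagonal. Dividing its entries by the divisors thus multiplies its operator norm by at most $C\<k\>^\tau/\gamma$. The Lipschitz estimate follows by differencing the divisors. These are the bounds required by the iteration. Each generating function is real, has weight at most $2$, and commutes with mass and momentum. So the structure is preserved at every step.
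\end{proof}

\end{document}
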